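\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CMSO}{\mathrm{CMSO}_2}
\newcommand{\adh}{\operatorname{adh}}
\newcommand{\mar}{\operatorname{mar}}
\newcommand{\vi}{\vskip 0.1in \noindent}

\begin{document}
\title[Planarity with Three Messages of Constant Size]
{Planarity can be Verified Exactly with Three Messages of Constant Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
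In a distributed interactive proof, as defined by Kol, Oshman and Saxena,
the vertices of a graph exchange messages with a prover and then decide by
looking at their neighbours. We show that planarity has such a proof with
three messages and a constant number of bits per vertex. Every non-planar
graph is rejected with high probability, and neither identifiers nor a
degree bound are needed. The best earlier protocol we know of uses
$O(\log^* n)$ messages, whose size grows with the maximum degree. We prove
the same result for every fixed surface and for every $\CMSO$-definable
class of bounded tree-width. For bounded degree and bounded tree-width we
also prove the converse: constantly many messages of constant size verify
precisely the $\CMSO$-definable properties.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
We study how much a network can learn about itself in \textbf{constant-time},
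in the sense of Naor and Stockmeyer \cite{NS}. Each vertex of a connected
graph inspects a ball of fixed radius and then accepts or rejects. The graph
is accepted if no vertex rejects. In a \textbf{proof labeling scheme}
\cite{KKP} a prover first writes a label on every vertex. Labels from a
fixed finite set are not enough for planarity: on graphs with $n$ vertices,
$\Theta(\log n)$ bits are necessary and sufficient \cite{FFP}.
\vi
Elek \cite{Elek} showed that a finite label set does suffice for an
\textbf{approximate} verification of bounded-degree planar graphs, in which
graphs close to being planar may be accepted as well. Esperet and Norin
\cite{EN} removed the degree bound. In these schemes a large toroidal grid
can pass for a planar graph, and the radius of the inspected balls grows as
the error tends to zero.
\vi
There is another way to relax proof labeling schemes. In the
\textbf{distributed interactive proofs} of Kol, Oshman and Saxena \cite{KOS}
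the vertices toss coins and the prover has to respond to them. We will use
the following pattern.
\vi
$\bullet$ The prover labels the vertices by elements of a finite set.
\vi
$\bullet$ Each vertex tosses a constant number of coins and shows them to the
prover.
\vi
$\bullet$ The prover labels the vertices once more, and each vertex decides
from its own coins and the labels of itself and its neighbours.
\vi
\textbf{Our result.} This is enough to verify \textbf{planarity exactly}
(Theorem~\ref{main}). A planar graph is always accepted. Any other graph,
even one with a single offending edge, is rejected with probability at least
$3/4$. The label set depends neither on the size of the graph nor on its
degrees. The same holds for embeddability in any \textbf{fixed surface}, and
for all properties of \textbf{bounded tree-width} that are definable in
counting monadic second-order logic. This covers every minor-closed class
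that omits a planar graph. For bounded degree and bounded tree-width, we
show that no further property can be verified, whatever constant number of
messages is allowed (Theorem~\ref{char}). For arbitrary minor-closed classes
we obtain only an approximate verification (Corollary~\ref{approx}).
\vi
\textbf{Related work.} Naor, Parter and Yogev \cite{NPY} verified planarity
with three messages of $O(\log n)$ bits. Gil and Parter \cite{GP1} obtained
five messages of $O(\log\log n+\log\Delta)$ bits, where $\Delta$ is the
maximum degree. They then obtained, for each $1\le r\le\log^* n$, a protocol
with $O(r)$ messages of $O(\log^{(r)}n+(\log\Delta)/r)$ bits, where
$\log^{(r)}$ is the iterated logarithm \cite{GP2}. Theorem~\ref{main} removes
the dependence on both $n$ and $\Delta$.
\vi
Without interaction, $O(\log n)$ bits suffice for surfaces \cite{FFP2,EL} and
for monadic second-order properties of bounded tree-width \cite{CKM}. We use
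several ideas from these papers. Our two randomized tests are variants of the
spanning tree protocol of \cite{NPY}. Counting faces was used in \cite{EL}
and cutting surfaces open in \cite{FFP2}. The guidance systems of
Boja\'nczyk and Pilipczuk \cite{BP} were brought into local certification by
Cook, Kim and Masa\v{r}\'ik \cite{CKM}. The main new ingredient is a
characterization of planarity, given in Section~\ref{planar}, that involves
only a bounded amount of data per vertex and statements about connected
components. In particular, it never records the cyclic order of the edges
around a vertex.

\section{Interactive proofs in constant-time}\label{defs}
\noindent
Graphs are finite and simple unless they are called multigraphs. We write
$[c]=\{1,\dots,c\}$. A \textbf{property} is a class of connected graphs that
is closed under isomorphism. Vertices have no identifiers.
\vi
A \textbf{protocol} is given by a finite set $Q$, a local horizon $r\ge1$, a
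number $m$ of messages, a sender for each message, and a verifier. On a graph
$G$, every message is a function $V(G)\to Q$. If the sender is the prover,
the function may depend on $G$ and on all earlier messages. Otherwise its
values are independent and uniformly random. After the last message each
vertex carries an element of $Q^m$. The \textbf{verifier} is a set of
$Q^m$-labeled rooted graphs, and a vertex accepts if its labeled ball of
radius $r$ belongs to this set. The \textbf{value} of $G$ is the maximum,
over all strategies of the prover, of the probability that all vertices
accept.

\begin{definition}
Let $\cP$ be a property of graphs of maximum degree at most $d$. It can be
\textbf{verified interactively in constant-time} if there is a protocol for
which the graphs in $\cP$ have value at least $2/3$, and all other connected
graphs of maximum degree at most $d$ have value at most $1/3$.
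\end{definition}
\noindent
Our protocols satisfy stronger requirements.

\begin{definition}
In a \textbf{three-message protocol} the first and third messages come from
the prover and the second is random. The decision of a vertex depends only on
its own three labels and on the multiset of the pairs of prover labels at its
neighbours. A property $\cP$ can be \textbf{verified with three messages} if
there is such a protocol for which the graphs in $\cP$ have value $1$ and all
other connected graphs have value at most $1/4$.
\end{definition}
\noindent
In the logic $\CMSO$ one may quantify over vertices, edges, sets of vertices
and sets of edges. One may speak about incidence and about the size of a set
modulo a fixed integer. Here are our two theorems.

\begin{theorem}\label{main}
The following properties can be verified with three messages:
\begin{enumerate}
\item planarity;
\item embeddability in a fixed closed surface, orientable or not;
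\item every $\CMSO$-definable property whose members have bounded
tree-width.
\end{enumerate}
\end{theorem}
\noindent
The proof gives error $2^{-t}$ with $O(t)$ bits per vertex, for any $t$.
A minor-closed class that omits a planar graph has bounded tree-width
\cite{RS5}. It is $\CMSO$-definable because it has finitely many forbidden
minors \cite{RS20}. So its connected members form a property as in (3).

\begin{theorem}\label{char}
Let $\cP$ be a property whose members have bounded degree and bounded
tree-width. The following are equivalent:
\begin{enumerate}
\item[(i)] $\cP$ can be verified interactively in constant-time;
\item[(ii)] $\cP$ can be verified with three messages;
\item[(iii)] $\cP$ is $\CMSO$-definable.
\end{enumerate}
\end{theorem}
\noindent
Thus in this setting more messages, a larger horizon and two-sided error add
no power.

\section{Marking schemes}\label{schemes}
\noindent
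We first introduce a deterministic notion in which all our constructions will
be phrased.
\vi
A \textbf{decoration} $\lambda$ of $G$ assigns an element of a fixed finite
set to every vertex $x$ and to every ordered pair $(x,y)$ of adjacent
vertices. The \textbf{view} of $x$ consists of $\lambda(x)$ and the multiset
of the triples $(\lambda(y),\lambda(x,y),\lambda(y,x))$, where $y$ runs over
the neighbours of $x$. A \textbf{local test} is a set of allowed views. Data
attached to an edge are written on both of its ordered pairs, and the local
test checks that the two copies are consistent.
\vi
Fix a constant $c$. A \textbf{local graph over $G$} is a graph $J$ whose
vertices, called \textbf{nodes}, are elements of $V(G)\times[c]$. We say that
the node $(x,i)$ is \textbf{hosted} by $x$, and we require that adjacent
nodes have equal or adjacent hosts. Some nodes may be \textbf{marked}.
A local graph can be written into a decoration. The label of $x$ lists the
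nodes of $x$, their marks and the edges among them. The data on an edge $xy$
list the edges between the nodes of $x$ and the nodes of $y$. Labels from a
finite set on the nodes and edges of $J$ can be written down in the same way.

\begin{definition}
A \textbf{marking scheme} consists of a finite label set and a local test,
such that every decoration passing the test at all vertices describes two
local graphs $J^{\le}$ and $J^{\ge}$. Such a decoration is \textbf{valid} if
\begin{itemize}
\item every component of $J^{\le}$ contains at most one marked node, and
\item every component of $J^{\ge}$ contains at least one marked node.
\end{itemize}
\end{definition}
\noindent
We may impose either condition on a bounded number of local graphs, by taking
their disjoint union. When we build a local graph from other data, it is
understood that the graph is added to the decoration and that the local test
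checks the construction. Since $G$ is a local graph over itself, a scheme can
require that a connected graph has exactly one vertex of a given kind.

\begin{lemma}\label{compose}
Suppose that a decoration of $G$ describes a local graph $H$. Then any
marking scheme can be run on $H$. That is, there is a scheme on $G$ whose
valid decorations describe precisely the pairs consisting of $H$ and a valid
decoration of $H$.
\end{lemma}
\proof
Write the decoration of $H$ into that of $G$. The view of $x$ then determines
the views in $H$ of the nodes hosted by $x$. A local graph over $H$ is also a
local graph over $G$, with a larger constant. \qed

\section{Marking schemes and the interactive proofs}\label{protocol}
\noindent
A \textbf{star colouring} is a proper vertex colouring in which no path on
four vertices has only two colours. Ne\v{s}et\v{r}il and Ossona de Mendez
\cite{NO} proved that the graphs of any proper minor-closed class have star
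colourings with a bounded number of colours.

\begin{proposition}\label{compile}
For every marking scheme and every $s$ there is a three-message protocol
with the following properties.
\begin{itemize}
\item A graph that has a valid decoration and a star colouring with $s$
colours has value $1$.
\item A graph that has no valid decoration has value at most $1/4$.
\end{itemize}
\end{proposition}
\proof
We first explain how the prover sends a decoration using only vertex labels.
The label of $x$ contains $\lambda(x)$, a colour $\kappa(x)\in[s]$, and a
table with one entry for each colour. An entry is either blank or a pair of
labels. For an edge $xy$, both ends can read the entry of $x$ for
$\kappa(y)$ and the entry of $y$ for $\kappa(x)$. They reject unless exactly
one of the two is non-blank. If it is the entry of $x$, they interpret it as
$(\lambda(x,y),\lambda(y,x))$. So either some vertex rejects, or the message
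defines a decoration and each vertex knows its view.

If $\kappa$ is a star colouring, then every decoration can be sent in this
way. Indeed, for each edge $xy$, either $y$ is the only neighbour of $x$ with
colour $\kappa(y)$, or $x$ is the only neighbour of $y$ with colour
$\kappa(x)$. Hence each edge has a table entry that no other edge can read.
\vi
The protocol is as follows.
\begin{enumerate}
\item The prover sends a decoration, and the vertices apply the local test.
\item Every vertex chooses an independent random bit $\xi(u)$ for each node
$u$ of $J^{\le}$ or $J^{\ge}$ that it hosts.
\item The prover sends a bit $a(u)$ for each node of $J^{\le}$ and a bit
$b(e)$ for each edge of $J^{\ge}$, again in the form of a decoration.
\end{enumerate}
The hosts check that $a$ has the same value at adjacent nodes of $J^{\le}$,
and that $a(u)=\xi(u)$ at its marked nodes. They also check that
\begin{equation}\label{flow}
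\sum_{e\ni u}b(e)\equiv\xi(u)\pmod 2
\end{equation}
at every unmarked node $u$ of $J^{\ge}$.

Suppose that the first message is a valid decoration. The prover lets $a$ be
constant on each component of $J^{\le}$, equal to the bit of its marked node
if there is one. In each component of $J^{\ge}$ the prover takes a spanning
tree rooted at a marked node. For a tree edge $e$, let $b(e)$ be the sum
modulo $2$ of the random bits below $e$. Let $b$ be zero on the other edges.
Then all checks succeed.

Suppose that the first message passes the local test but is not valid. If a
component of $J^{\le}$ has two marked nodes, then their bits differ with
probability $1/2$, and in that case no function $a$ passes the checks. If a
component of $J^{\ge}$ has no marked node, then summing \eqref{flow} over it
shows that its random bits must have an even sum. This fails with probability
$1/2$. Performing steps (2) and (3) independently $t$ times in parallel, we
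get value at most $2^{-t}$. Take $t=2$. \qed

\section{Planar graphs}\label{planar}
\noindent
In this section we prove the central proposition of the paper.

\begin{proposition}\label{planarscheme}
There is a marking scheme such that a connected graph has a valid decoration
if and only if it is planar.
\end{proposition}
\noindent
We use Mac Lane's criterion \cite{Mac}: a graph is planar if and only if its
cycle space over $\F_2$ is spanned by a family of its elements in which every
edge occurs at most twice.
\vi
We would like the prover to exhibit the faces. However, a bounded label
cannot tell a vertex of large degree how its edges are paired into corners of
faces. So we will cut every face into two paths, in such a way that each
vertex is interior to at most two of the paths. The prover will specify only
which paths have the same ends. Lemma~\ref{pairing} will show that the paths
can then be reassembled into suitable faces.

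\vi\textbf{The decoration.} It contains the following data.
\begin{itemize}
\item Each vertex has a colour in $[6]$ and is a \emph{root}, a
\emph{terminal} or an \emph{inner} vertex. It owns two \emph{passes} and five
\emph{hubs}, which need not be used.
\item Each edge has two \emph{sides}. Each side has a colour in $[6]$ and its
own direction along the edge. At its tail $x$, a side either \emph{starts} at
$x$ or \emph{leaves} a specified pass of $x$. At its head $y$, it
\emph{enters} a specified pass or hub of $y$.
\item Each terminal may mark one side of one of its incident edges. No other
side is marked.
\item Each edge is assigned to one of its ends. A vertex receives at most
five edges and numbers them.
\end{itemize}
The last item lets us treat the sides as nodes of a local graph: the two
sides of an edge are hosted by the end to which it is assigned. Passes and
hubs are hosted by their owners.

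\vi\textbf{The local test.} Besides the restrictions above, each vertex $x$
checks the following.
\begin{enumerate}
\item[(T1)] Passes of $x$ are used only if $x$ is inner. A used pass is
entered by exactly one side and left by exactly one side, and these have the
same colour.
\item[(T2)] A side starting at $x$ has the colour of $x$. A side entering a
hub of $x$ has a different colour from $x$.
\item[(T3)] Each hub of $x$ is entered by an even number of sides.
\end{enumerate}

\vi\textbf{The conditions on components.} Let $S$ be the local graph whose
nodes are the sides, the used passes and the used hubs, with each side joined
to the passes and hubs that it leaves or enters.
\begin{enumerate}
\item[(M1)] Add to $S$ a node for each vertex $x$, joined to the sides
starting at $x$, and mark just these new nodes. Every component has at most
one marked node.
\item[(M2)] Add to $S$ an edge between the two sides of each edge of $G$.
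Every component of the resulting graph $S^*$ has a marked side.
\item[(M3)] Every component of $G$ contains a root.
\end{enumerate}

\vi
Fix a valid decoration of a connected graph $G=(V,E)$. By (T1), the passes
link the sides into directed chains, which we call \textbf{strands}. A strand
is either \emph{closed}, or it is \emph{open}, in which case it starts at a
vertex and ends in a hub. For a strand $P$, let $z(P)\in\F_2^E$ be the sum of
the edges underlying its sides. Let $\partial:\F_2^E\to\F_2^V$ be the
boundary map.

If $P$ is closed, then $\partial z(P)=0$. By (M1), all strands ending in a
given hub of $x$ start at the same vertex $y$. By (T1) and (T2), $y\ne x$.
Hence all these strands satisfy
\begin{equation}\label{ends}
\partial z(P)=x+y\ne0.
\end{equation}

By (T3) we can split the strands ending in each hub into pairs. Given such a
\textbf{pairing}, let $D$ be the following multigraph on the set of strands.
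For each $e\in E$ it has an edge joining the strands that contain the two
sides of $e$. For each pair it has a \emph{pairing edge} joining the two
members.

\begin{lemma}\label{pairing}
There is a pairing for which $D$ has the same number of components as $S^*$.
\end{lemma}
\proof
First we show that, for any pairing, no pairing edge $PP'$ is a bridge of
$D$. Otherwise let $X$ be the component of $P$ after this edge is removed.
For each $e\in E$, the strands in $X$ contain both sides of $e$ or neither.
Hence $\sum_{R\in X}z(R)=0$. Apply $\partial$ to this sum. The closed strands
contribute zero. The open strands other than $P$ occur in $X$ together with
their partners, so they cancel by \eqref{ends}. We get $\partial z(P)=0$,
contradicting \eqref{ends}.

Now choose a pairing for which $D$ has the fewest components. Suppose that
two pairs $\{P,P'\}$ and $\{R,R'\}$ of the same hub lie in different
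components. Neither pairing edge is a bridge, so replacing these pairs by
$\{P,R\}$ and $\{P',R'\}$ merges the two components. This is impossible.
Therefore the strands of each hub lie in one component of $D$, and the
components of $D$ correspond to those of $S^*$. \qed

\begin{lemma}\label{sound}
A connected graph with a valid decoration is planar.
\end{lemma}
\proof
Take the pairing of Lemma~\ref{pairing}. Call each pair of open strands, and
each closed strand, a \emph{face}. For a face $F$, let $z(F)$ be the sum of
$z(P)$ over its strands. By \eqref{ends}, $z(F)$ lies in the cycle space of
$G$. Every edge has two sides, so it occurs in at most two of the vectors
$z(F)$. By Mac Lane's criterion, it remains to show that these vectors span a
space of dimension at least $|E|-|V|+1$.

Let $n_0,n_1,n_2$ be the numbers of roots, terminals and inner vertices. At
most $2n_2$ of the $2|E|$ sides leave a pass, and each of the others is the
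first side of an open strand. So there are at least $2|E|-2n_2$ open strands,
and the number $f$ of faces satisfies
$$f\ge|E|-n_2.$$
Contract the pairing edges of $D$. This gives a multigraph whose vertices are
the faces and whose edge set is $E$. The vectors $z(F)$ are the rows of its
incidence matrix over $\F_2$, where a loop gives a zero column. The rank of
this matrix is $f-q$, where $q$ is the number of components. By
Lemma~\ref{pairing} and (M2), $q\le n_1$. By (M3), $n_0\ge1$. Therefore
$$f-q\ \ge\ |E|-n_2-n_1\ =\ |E|-|V|+n_0\ \ge\ |E|-|V|+1.\qquad\qed$$

\begin{lemma}\label{complete}
Every connected planar graph $G$ has a valid decoration.
\end{lemma}
\proof
Choose one vertex $o$ to be the root. If $G$ has no edges, we are done. For
each block $B$, let $s_B$ be its vertex nearest to $o$, and let $t_B$ be a
neighbour of $s_B$ in $B$. Every vertex $x\ne o$ belongs to exactly one block
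$B$ with $x\ne s_B$. Make $x$ a terminal if $x=t_B$, and an inner vertex
otherwise.

Draw each block separately in the plane, with the edge $s_Bt_B$ on its outer
face. The sides of an edge are its two incidences with faces of this drawing.
We use the standard properties of plane bipolar orientations \cite{TT}.
A $2$-connected plane graph $B$ as above has an acyclic orientation with
unique source $s_B$ and unique sink $t_B$. In this orientation:
\begin{itemize}
\item the boundary of each face consists of two directed paths with the same
first vertex and the same last vertex, called the \emph{poles} of the face;
\item at each vertex other than $s_B$ and $t_B$, exactly two corners lie
between an incoming and an outgoing edge.
\end{itemize}
If $B$ is a single edge, its one face has poles $s_B,t_B$, and we regard the
two sides of the edge as its two boundary paths.

These boundary paths will be the strands. A boundary path runs through a
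vertex precisely at a corner between an incoming and an outgoing edge. So an
inner vertex needs two passes and the other vertices need none.

Let $\Gamma$ be the simple graph on $V(G)$ that joins the two poles of each
face of each block. For one block this graph is planar, since the poles can
be joined inside the face. The graphs of the different blocks are glued at
cut vertices along a tree, so $\Gamma$ is planar. In particular it is
$5$-degenerate. Colour $\Gamma$ properly with six colours, and assign each of
its edges to one of its ends so that every vertex receives at most five.

If the edge $xy$ of $\Gamma$ is assigned to $x$, reserve a hub of $x$ for it.
For every face with poles $x$ and $y$, direct both of its boundary paths from
$y$ to $x$, give their sides the colour of $y$, and let them end in this hub.
Let $t_B$ mark a side of the edge $s_Bt_B$. Finally, assign the edges of $G$
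to their ends using the $5$-degeneracy of $G$.

Conditions (T1)--(T3) and (M3) clearly hold. All strands ending in a hub
start at the same vertex, which gives (M1). The two boundary paths of a face
are joined through their hub, and the dual of a connected plane graph is
connected. Hence all sides of a block $B$ lie in one component of $S^*$, and
this component contains the side marked by $t_B$. This gives (M2). \qed
\vi
Proposition~\ref{planarscheme} follows from Lemmas~\ref{sound}
and~\ref{complete}.

\section{Surfaces}\label{surfaces}

\begin{proposition}\label{surfacescheme}
For every closed surface $\Sigma$ there is a marking scheme such that a
connected graph has a valid decoration if and only if it embeds in $\Sigma$.
\end{proposition}
\proof
The decoration either claims that $G$ is planar, in which case we use
Proposition~\ref{planarscheme}, or describes how to cut $G$ open. The local
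test checks that neighbours agree on the choice. For the standard facts on
embeddings used below, see \cite{MT}.

A \emph{pattern} is a connected multigraph $K_0$, embedded in a closed
surface $\Sigma_0$ other than the sphere, such that:
\begin{itemize}
\item $K_0$ is a single loop or has minimum degree at least $3$;
\item the embedding has exactly one face, and this face is a disc;
\item $\Sigma$ is the connected sum of $\Sigma_0$ and a closed surface,
possibly the sphere.
\end{itemize}
By Euler's formula there are finitely many patterns up to homeomorphism. Fix
directions on their edges. Note that every graph embeddable in $\Sigma_0$ is
embeddable in $\Sigma$.

Let $G$ be a connected non-planar graph embeddable in $\Sigma$. It has a
cellular embedding in a surface $\Sigma_0$ as above. Delete the edges dual to
a spanning tree of the dual graph, and then repeatedly delete vertices of
degree one. What remains is a subgraph $K$ with a single face, which is a
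subdivision of a pattern.

\vi\textbf{Describing $K$.} Every vertex is told the pattern $K_0$, and
neighbours check that they agree. For each vertex of $K_0$ we require that
exactly one vertex of $G$ represents it, and no vertex of $G$ may represent
two. Each edge of $K$ is directed and is labeled by an edge of $K_0$.
A representative checks that its edges in $K$ correspond bijectively to the
edge-ends at its vertex of $K_0$. Every other vertex of $K$ checks that it
has one incoming and one outgoing edge in $K$, with the same label. We also
require that every component of $K$ contains a representative. This excludes
additional cycles, so these conditions say exactly that $K$ is a subdivision
of $K_0$.

\vi\textbf{Cutting.} Cutting $\Sigma_0$ along $K$ gives a closed disc bounded
by a cycle $C$. This cycle has two edges for each edge of $K$, and one vertex
for each corner of the embedded graph $K$. The corners at a representative
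are determined by the pattern. Any other vertex of $K$ has one corner on each
side of its edge of $K_0$. Thus $C$ is a local graph over $G$, and the local
test can check its construction.

For each edge outside $K$ and each of its ends $x$ in $K$, the decoration
specifies a corner at $x$. Let $G'$ consist of $C$, the vertices outside $K$,
and the edges outside $K$, attached at the specified corners. Let $G''$ be
obtained from $G'$ by adding a new copy $C'$ of $C$ and joining each vertex
of $C$ to its copy. Then $G''$ is a connected local graph over $G$. Using
Lemma~\ref{compose}, we run the scheme of Proposition~\ref{planarscheme}
on $G''$.

\vi
If the data come from an embedding of $G$ as above, then $G'$ is drawn in the
disc and $C'$ can be drawn outside it. So $G''$ is planar and a valid
decoration exists.

Conversely, suppose that $G''$ is planar. Contract $C'$ to a vertex $w$ and
take a plane drawing. The edges at $w$ divide one side of $C$ into triangles.
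The part of $G'$ inside such a triangle is attached only to the two ends of
one edge of $C$, so it can be redrawn close to that edge on the other side.
Hence $G'$ has a drawing in a closed disc with boundary $C$. Gluing this disc
back along $K$ gives an embedding of $G$ in $\Sigma_0$, and so $G$ embeds in
$\Sigma$. \qed

\section{Bounded tree-width}\label{treewidth}

\begin{proposition}\label{twscheme}
For every $\CMSO$-definable property $\cP$ of bounded tree-width there is a
marking scheme such that a connected graph has a valid decoration if and only
if it is in $\cP$.
\end{proposition}
\noindent
We need a tree decomposition whose tree is a local graph. We derive one from
two results of \cite{BP}, which were combined for a similar purpose in
\cite{CKM}.
\vi
Let $(T,\beta)$ be a rooted tree decomposition. The \emph{adhesion}
$\adh(t)$ of a node is the intersection of its bag with the bag of its
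parent, and is empty at the root. The \emph{margin} is
$\mar(t)=\beta(t)\setminus\adh(t)$. The margins partition the vertex set. The
\emph{component} of $t$ is the union of the margins of $t$ and its
descendants. The decomposition is \emph{sane} if, for each $t$, the margin is
nonempty, the component induces a connected graph, and every vertex of the
adhesion has a neighbour in the component. The \emph{marginal graph} $M_t$
has vertex set $\mar(t)$. Two of its vertices are adjacent if they are
adjacent in $G$ or lie together in the adhesion of a child of $t$.

A \emph{guidance system} is a family of rooted trees that are subgraphs of
$G$. It is \emph{$c$-colourable} if it is a union of $c$ subfamilies, each
consisting of vertex-disjoint trees. It \emph{captures} a set $X$ if there is
a vertex $u$ such that each $x\in X$ is the root of a tree containing $u$.

\begin{lemma}[Boja\'nczyk and Pilipczuk \cite{BP}]\label{bp}
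For every $k$ there is a constant $c$ with the following properties.
\begin{enumerate}
\item[(a)] Every connected graph of tree-width at most $k$ has a sane tree
decomposition whose marginal graphs have path-width at most $2k+1$, and whose
adhesions are all captured by one $c$-colourable guidance system.
\item[(b)] Every graph of path-width at most $2k+1$ has a tree decomposition
whose bags are all captured by one $c$-colourable guidance system.
\end{enumerate}
\end{lemma}
\noindent
Two vertex sets \emph{touch} if they intersect or are joined by an edge. Say
that a graph $G'$ on $V(G)$ is \textbf{$c$-routed} in $G$ if there are sets
$R_x\ni x$, connected in $G$, such that every vertex lies in at most $c$ of
them and $R_x$ touches $R_y$ whenever $xy\in E(G')$. If $G'$ is $c$-routed in
$G$ by the sets $R_x$, and $G''$ is $c'$-routed in $G'$ by the sets $Z_y$,
then $G''$ is $cc'$-routed in $G$ by the sets $\bigcup_{x\in Z_y}R_x$.

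\begin{lemma}\label{chordal}
For every $k$ there is a constant $c$ such that every connected graph $G$ of
tree-width at most $k$ is a spanning subgraph of a chordal graph that is
$c$-routed in $G$ and has no clique with more than $c$ vertices.
\end{lemma}
\proof
Let $c_0$ be the constant of Lemma~\ref{bp} and take the decomposition in
(a). Its adhesions have size at most $c_0$. Let $G_1$ be obtained from $G$ by
making each adhesion a clique. Let $R_x$ consist of $x$ and the vertices of
the guiding trees rooted at $x$. These sets show that $G_1$ is
$(c_0+1)$-routed in $G$.

Each $M_t$ is a subgraph of $G_1$. It is connected, because the component of
$t$ is connected and every excursion into the component of a child can be
replaced by an edge of $M_t$. The connectivity of the component also shows
that the adhesion of each child meets $\mar(t)$. Now let $y\in\adh(t)$.
Either $y$ has a neighbour in $\mar(t)$, or it has a neighbour in the
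component of a child and so belongs to the adhesion of that child. In both
cases $y$ has a neighbour in $\mar(t)$ in the graph $G_1$.

Apply (b) to each $M_t$. For $y\in\mar(t)$, let $Z_y$ consist of $y$, the
vertices of the guiding trees in $M_t$ rooted at $y$, and all the sets
$\mar(t')$ with $y\in\adh(t')$. By the previous paragraph $Z_y$ is connected
in $G_1$. Each vertex lies in at most $2c_0+1$ of these sets.

Add $\adh(t)$ to every bag of the decomposition of $M_t$. For each child $t'$
of $t$, attach the decomposition belonging to $t'$ at a bag containing
$\adh(t')\cap\mar(t)$. Such a bag exists because this set is a clique of
$M_t$. The result is a tree decomposition of $G$ with bags of size at most
$2c_0$, and $Z_x\cap Z_y\ne\emptyset$ whenever $x$ and $y$ share a bag.
Making all bags cliques, we get a chordal graph that is routed in $G_1$, and
hence in $G$. \qed

\begin{lemma}\label{localtree}
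For every $k$ there is a constant $c$ such that every connected graph $G$ of
tree-width at most $k$ has a rooted tree decomposition $(T,\beta)$ with the
following properties. The bags have size at most $c$. The tree $T$ is a local
graph over $G$ with at most $c$ nodes per host. For each vertex $x$, the
highest node $h(x)$ whose bag contains $x$ is hosted by $x$.
\end{lemma}
\proof
Take the chordal graph of Lemma~\ref{chordal}, with its sets $R_x$, and a
perfect elimination ordering. Let $N^+(x)$ be the set of later neighbours of
$x$. It is nonempty unless $x$ is the last vertex. Let $p(x)$ be its first
element. With parent function $p$, the bags $\{x\}\cup N^+(x)$ form a tree
decomposition in which the highest bag containing $x$ is that of $x$.

We expand this tree. Replace $x$ by a copy $T_x$ of a spanning tree of
$G[R_x]$, rooted at the copy $h(x)$ of $x$. All its bags are
$\{x\}\cup N^+(x)$. If $x$ is not last, choose a path in $G[R_x]$ from $x$ to
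a vertex equal or adjacent to some $z\in R_{p(x)}$. Insert a new copy of this
path, with all bags $N^+(x)$, leading upwards from $h(x)$ to the copy of $z$
in $T_{p(x)}$. Each copy of a vertex is hosted by that vertex. A vertex hosts
at most two nodes for each set $R_x$ containing it, and the lemma follows.
\qed

\vi\textit{Proof of Proposition~\ref{twscheme}.}
Let the sentence $\varphi$ define $\cP$, and let $c$ be given by
Lemma~\ref{localtree}. Consider graphs in which some vertices carry distinct
names from $[c]$. There are three operations on such graphs: gluing two of
them by identifying vertices with the same name, adding an edge between two
named vertices, and forgetting a name. By Courcelle's theorem \cite{Cou},
these graphs fall into finitely many \emph{types}, such that the type
determines whether $\varphi$ holds, and the type of the result of each
operation is determined by the types of its arguments.

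The decoration describes a local graph $T$ with directed edges. Each vertex
$x$ has a colour $\gamma(x)\in[c]$ and a distinguished node $h(x)$ that it
hosts. Each node $t$ has a set $B(t)\subseteq[c]$ and a type $\theta(t)$.
Each edge of $G$ has a direction. Put
$B^-(t)=B(t)\setminus\{\gamma(x)\}$ if $t=h(x)$, and $B^-(t)=B(t)$ at all
other nodes. The local test checks the following.
\begin{enumerate}
\item Each node has at most one outgoing edge, leading to its \emph{parent}.
Each vertex hosts at most one node without a parent, called a \emph{root}.
\item $\gamma(x)\in B(h(x))$. For a root $t$ we have $B^-(t)=\emptyset$. For
any other node, $B^-(t)$ is contained in the set $B$ of its parent.
\item If $x\to y$ is an edge of $G$, then $\gamma(y)\in B^-(h(x))$.
\item The type $\theta(t)$ is obtained as follows. Start with isolated
vertices named by $B(t)$ and glue on the types of all children. If $t=h(x)$,
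add an edge between the names $\gamma(x)$ and $\gamma(y)$ for each $x\to y$,
and then forget $\gamma(x)$.
\item The type of a root satisfies $\varphi$.
\end{enumerate}
We require that at most one vertex of $G$ hosts a root, and that every
component of $T$ contains a root. Together with (1), this makes $T$ a rooted
tree.

Finally, let $J$ be the local graph with nodes $(t,i)$ for $i\in B(t)$. If
$i\in B^-(t)$, join $(t,i)$ to $(t',i)$, where $t'$ is the parent of $t$. For
each edge $x\to y$, join $(h(x),\gamma(y))$ to $(h(y),\gamma(y))$. Mark the
nodes $(h(x),\gamma(x))$. We require that every component of $J$ has at most
one marked node.

Consider a valid decoration. Starting from $(t,i)$ and moving upwards as long
as $i\in B^-$, we arrive at a marked node $(h(w),\gamma(w))$. Write
$v(t,i)=w$ and $\beta(t)=\{v(t,i):i\in B(t)\}$. The nodes whose bags contain
$w$ form a subtree with top $h(w)$. For an edge $x\to y$, the condition on
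$J$ gives $v(h(x),\gamma(y))=y$. So $(T,\beta)$ is a tree decomposition of
$G$, and (4) introduces every edge of $G$ exactly once, with the correct
ends.

Let $G_t$ consist of the vertices in the bags of the subtree rooted at $t$
and the edges $x\to y$ with $h(x)$ in that subtree. Give $v(t,i)$ the name
$i$ for $i\in B^-(t)$. By induction from the leaves, $\theta(t)$ is the type
of $G_t$. At the root $G_t=G$, so $G$ satisfies $\varphi$ by (5).

Conversely, let $G\in\cP$ and take the decomposition of
Lemma~\ref{localtree}. Working down from the root, colour $V(G)$ with $c$
colours so that the vertices of each bag have distinct colours. Let $B(t)$ be
the set of colours of $\beta(t)$. For each edge $xy$, one of $h(x),h(y)$ is a
proper ancestor of the other. Direct the edge towards the vertex with the
higher node, and use the true types. Each component of $J$ then consists of
the nodes $(t,\gamma(w))$ with $w\in\beta(t)$, for a single vertex $w$. So
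this decoration is valid. \qed

\section{Verifiability implies finite index}\label{index}
\noindent
A \textbf{$k$-boundaried graph} has $k$ distinguished vertices, numbered
$1,\dots,k$. The gluing $A\oplus B$ is obtained from the disjoint union by
identifying boundary vertices with the same number and merging parallel
edges. Write $A\equiv A'$ if, for every $B$, we have $A\oplus B\in\cP$ if and
only if $A'\oplus B\in\cP$. The property $\cP$ has \textbf{finite index} if
$\equiv$ has finitely many classes for each $k$.

The next proposition does not assume bounded tree-width. Its proof is in the
spirit of Rabin's theorem on probabilistic automata with an isolated
cut-point \cite{Rab}.

\begin{proposition}\label{finite}
If a property $\cP$ of graphs of maximum degree at most $d$ can be verified
interactively in constant-time, then it has finite index.
\end{proposition}
\proof
Let the protocol have $m$ messages and horizon $r$. The case $k=0$ is
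trivial, since the members of $\cP$ are connected. Let $k\ge1$. The graphs
$A$ that have a vertex of degree greater than $d$, or a component avoiding
the boundary, are all equivalent, because $A\oplus B$ is never in $\cP$.

For the remaining graphs $A$, let $Z$ be the boundaried graph induced by the
vertices within distance $2r$ of the boundary. There are finitely many
possibilities for $Z$, and for the partition of the boundary according to the
components of $A$. It is enough to consider the graphs $A$ with a fixed $Z$
and a fixed partition. For these graphs, whether $A\oplus B$ is connected and
has maximum degree at most $d$ depends only on $B$.

Call a vertex of $A$ \emph{deep} if its distance from the boundary exceeds
$r$. The ball of radius $r$ around a deep vertex does not depend on $B$. The
ball around any other vertex of $A\oplus B$ lies in $Z\oplus B$.

Put $\eta=1/(4m)$. For $i=m,m-1,\dots,0$ we define a finite set $\Theta_i$,
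independent of $A$, and an element $\theta_i(A,\tau)\in\Theta_i$ for each
transcript $\tau$ of the first $i$ messages on $V(A)$.
\begin{itemize}
\item $\theta_m(A,\tau)$ records the restriction of $\tau$ to $Z$ and whether
all deep vertices accept.
\item If message $i+1$ comes from the prover, $\theta_i(A,\tau)$ is the set
of all $\theta_{i+1}(A,\tau')$, where $\tau'$ extends $\tau$ by one message.
\item If message $i+1$ is random, $\theta_i(A,\tau)$ is the distribution of
$\theta_{i+1}(A,\tau')$, with each probability rounded down to a multiple of
$\eta/|\Theta_{i+1}|$.
\end{itemize}
We claim the following. Suppose that $\theta_i(A,\tau)=\theta_i(A',\tau')$,
and let $\sigma$ be a transcript of $i$ messages on the non-boundary vertices
of $B$. Then the optimal acceptance probabilities of $A\oplus B$ after
$(\tau,\sigma)$ and of $A'\oplus B$ after $(\tau',\sigma)$ differ by at most
$(m-i)\eta$.

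For $i=m$ this follows from the description of the balls. We proceed by
downward induction. If message $i+1$ comes from the prover, any move on $A$
can be matched by a move on $A'$ giving the same $\theta_{i+1}$, and vice
versa. We use the same move on the rest of $B$. If the message is random, the
two distributions of $\theta_{i+1}$ have total variation distance at most
$\eta$. So we can couple the messages on $A$ and $A'$ to give the same
$\theta_{i+1}$ with probability at least $1-\eta$. On the rest of $B$ we use
the same independent random labels. This proves the claim.

Hence, if $A$ and $A'$ have the same $\theta_0$, the values of $A\oplus B$
and $A'\oplus B$ differ by at most $1/4$ for every $B$. They cannot be
respectively at least $2/3$ and at most $1/3$, in either order. Therefore
$A\equiv A'$. \qed

\section{The Proof of the Main Theorems}

\noindent\textit{Proof of Theorem~\ref{main}.}
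By Propositions~\ref{planarscheme}, \ref{surfacescheme} and~\ref{twscheme},
each of the properties in the theorem consists of exactly the connected
graphs that have a valid decoration in some marking scheme. Each property is
contained in a proper minor-closed class, so its members have star colourings
with a bounded number of colours. Proposition~\ref{compile} gives the
protocol. \qed

\vi\textit{Proof of Theorem~\ref{char}.}
Theorem~\ref{main} shows that (iii) implies (ii), and (ii) clearly implies
(i). Assume (i). By Proposition~\ref{finite}, $\cP$ has finite index. The main
theorem of \cite{BP} states that a class of bounded tree-width with finite
index is $\CMSO$-definable. This gives (iii). \qed

\vi
For the remaining minor-closed classes we obtain the following statement.
Unlike the constant-size approximate schemes of \cite{Elek,EN}, it uses
interaction. In return it has horizon $1$, and the class need not be closed
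under disjoint unions.

\begin{corollary}\label{approx}
Let $\cC$ be a proper minor-closed class and $\eps>0$. There is a
three-message protocol for which the connected members of $\cC$ have value
$1$, and a connected graph $G$ has value at most $1/4$ whenever more than
$\eps|V(G)|$ edges must be deleted from it to obtain a member of $\cC$.
\end{corollary}
\proof
There is a constant $C$ such that every member of $\cC$ has at most $C$ times
as many edges as vertices. Take an integer $p\ge\max(2,2C/\eps)$. By
\cite{DeV}, there is $k\ge1$ such that the edges of any $G\in\cC$ can be
split into $p$ sets, the removal of any one of which leaves tree-width at
most $k$. If $G$ is connected, we can restore the connectivity of each of
these $p$ subgraphs by adding back edges as bridges. The tree-width stays at
most $k$.

Our decoration describes spanning subgraphs $G_1,\dots,G_p$ such that each
edge of $G$ is missing from at most one of them. It selects exactly one
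vertex of $G$, and every component of each $G_i$ must contain this vertex. On
each $G_i$ we run the scheme of Proposition~\ref{twscheme} for the connected
members of $\cC$ of tree-width at most $k$. By the first paragraph, every
connected member of $\cC$ has a valid decoration. Conversely, if a valid
decoration exists, then $|E(G)|\le|E(G_1)|+|E(G_2)|\le2C|V(G)|$. So some
$G_i\in\cC$ misses at most $|E(G)|/p\le\eps|V(G)|$ edges. Now apply
Proposition~\ref{compile}. \qed

\vi
We have not proved that every minor-closed class can be verified exactly with
three messages. The knotlessly embeddable graphs, for instance, are not
covered by Theorem~\ref{main}. We also do not know whether the first message
of the prover can be omitted in the case of planarity.

\end{document}
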